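\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{example}[proposition]{Example}
\newtheorem*{theorem*}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Quasi-polynomial complexity for billiards in arbitrary polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the billiard in any polygon, we prove that the numbers of words, of generalized diagonals and of periodic families of length at most $n$ are bounded by $\exp(C(\log n)^{3/2})$. This gives the explicit subexponential estimate asked for by Katok, and improves the bound $\exp(n^\eps)$ obtained by Scheglov for almost every triangle. We also show that polyhedral billiards have zero topological entropy in every dimension.
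\end{abstract}

\maketitle

\section{Introduction}

Label the sides of a polygon $Q$ and code each billiard trajectory by the sides it hits. The number $p_Q(n)$ of words of length $n$ produced in this way is the \emph{complexity} of the billiard, and Katok's theorem \cite{katok} gives
$$\lim_{n\to\infty}\frac1n\log p_Q(n)=0.$$
The same holds for the number of \emph{generalized diagonals}, which are the trajectories from a corner to a corner, and for the number of families of parallel periodic trajectories.

Our problem is to replace this limit by an estimate. Katok asked for an explicit subexponential bound in the third of his ``five most resistant problems'' \cite{katok5}, and the growth is conjectured to be polynomial (see also \cite{gutkin}). When the angles are rational multiples of $\pi$, polynomial growth follows from Masur's theorem \cite{masur,cht}. For general polygons, polynomial bounds are known for the trajectories with a typical initial direction or a typical initial point \cite{gutkin-rams}.

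Katok's method is ergodic, and neither it nor the later proofs \cite{gkt,gutkin-haydn} give a rate. A second method, due to Scheglov, is arithmetical. Fast growth forces three vertices of some unfolding to be almost collinear, and a Diophantine condition on the angles forbids this. For Lebesgue almost every triangle it gave the bound $\exp(n^{\sqrt3-1+\eps})$ \cite{scheglov1}, and later $\exp(n^\eps)$ \cite{scheglov2}. To our knowledge this is the best result for irrational polygons, and no explicit bound was known for all of them.

Our attention to returns near the boundary comes from the work of Leplaideur and Saussol on large deviations of return times \cite{ls}. They squeeze a set between an inner and an outer approximation, and compare the two by sorting orbits according to how fast they return to a thin neighborhood of the boundary. Slow returns cost little and fast returns are negligible. Our argument has a similar shape: the set is the cell of all lines with a given word, the approximations have the size of two balls, and the vertices play the role of the boundary. If returns near the vertices are slow, the two approximations are comparable and a word has few continuations. A fast return nearly determines the whole word from a much shorter one. The outcome is the inequality
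\begin{equation}\label{eq-main}
p(2n)\le C\Big(\frac nk\Big)^2p(n)+n^C\,p(k)\qquad(k_0\le k\le n)
\end{equation}
for the complexity $p$ of the associated flat surface. Two further tools come from computer science: the packing argument for fat objects \cite{sho}, and a variant of a lemma of Goemans on integer combinations of real numbers (see \cite{radzik}).

The result holds for every polygon, with no condition on its angles or its shape. It does not reach the conjectured polynomial bound. We also treat polyhedra, for which zero entropy had been obtained in dimension three \cite{gkt,bedaride}; we know of no earlier proof in higher dimension.

\section{Statements}

In all the paper $Q\subset\R^d$, $d\ge2$, is a compact polyhedron: the union of a finite simplicial complex whose maximal simplices have dimension $d$. It need not be convex or simply connected. We consider trajectories which hit the boundary transversally and in the interior of the faces. We write $p_Q(n)$ for the number of sequences of $n$ faces hit successively by such a trajectory. The letters $c,C$ stand for positive constants which depend only on the table or surface at hand, and may change from line to line.

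\begin{theorem*}
Let $Q\subset\R^d$ be a compact polyhedron.
\begin{enumerate}
\item\label{point1} If $d=2$, then for every $n\ge2$
$$p_Q(n)\le\exp\big(C(\log n)^{3/2}\big).$$
The same bound holds for the number of generalized diagonals, and for the number of maximal families of parallel periodic trajectories, of length at most $n$.
\item\label{point2} For any $d$ we have $\log p_Q(n)=o(n)$. If the vertices of $Q$ have algebraic coordinates, then $\log p_Q(n)\le Cn^{1-1/D}$ with $D=d(d+1)/2$.
\end{enumerate}
\end{theorem*}

\begin{example}
Consider $N$ point particles with arbitrary masses, colliding elastically with each other and with the ends of a segment. The number of possible sequences of $n$ collisions is $e^{o(n)}$. For $N=2$ it is at most $\exp(C(\log n)^{3/2})$.
\end{example}
\begin{proof}
In the coordinates $\sqrt{m_i}\,x_i$ the motion is the billiard in a simplex of $\R^N$, whose faces correspond to the types of collision.
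\end{proof}

Point~\ref{point1} is a special case of a statement on \emph{cone surfaces}. By this we mean compact oriented surfaces obtained by gluing finitely many Euclidean triangles isometrically along their sides. The cone angles are arbitrary. A \emph{word} of length $n$ is a sequence $w=(e_0,\dots,e_n)$ of co-oriented edges crossed successively by a geodesic segment which avoids the vertices. Let $p(n)$ be the number of these words. A \emph{saddle connection} is a geodesic segment from a vertex to a vertex with no vertex inside.

\begin{proposition}\label{pro-cone}
On any cone surface, $p(n)\le\exp(C(\log n)^{3/2})$ for $n\ge2$. The same bound holds for the number of saddle connections, and for the number of maximal cylinders of closed geodesics, of length at most $n$.
\end{proposition}

\begin{proof}[Proof of point~\ref{point1}]
Cut $Q$ by diagonals into $K$ triangles and glue it to its mirror image along the boundary. Billiard trajectories lift to geodesics of this cone surface. A free flight visits each triangle at most once, so $p_Q(n)\le p(Kn)$. Generalized diagonals lift to saddle connections, and periodic families lift to cylinders of at most twice their length.
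\end{proof}

\medskip
\textit{Outline of the proof of the theorem: } Section~\ref{sec-cells} attaches to each word a cell in the space of lines. In Section~\ref{sec-approx} we compare the inner and outer approximations of a cell, and we show that the sizes of the cells have few orders of magnitude. Section~\ref{sec-count} derives \eqref{eq-main} and Proposition~\ref{pro-cone}. Section~\ref{sec-poly}, which is independent of the previous ones, proves point~\ref{point2}.

\section{Words and cells on a cone surface}\label{sec-cells}

We fix a cone surface. We first unfold its words in the plane, and then put on the space of lines a distance adapted to words of length $n$.

\subsection{Development of a word}

A word $w=(e_0,\dots,e_n)$ develops into a strip of triangles $\Delta_1,\dots,\Delta_n$ in the plane, where $\Delta_j$ has sides $e_{j-1}$ and $e_j$. The position of any one edge determines the strip. Let $V(w)\subset\R^2$ be the set of endpoints of the $e_j$. It has at most $n+2$ points and diameter at most $Cn$. A geodesic with word $w$ develops into an oriented line. We put $\sigma(v)=1$ for the points $v\in V(w)$ on its left and $\sigma(v)=-1$ for those on its right. These signs are given by the co-orientations, so they depend only on $w$.

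We identify an oriented line with its signed distance function $\ell$, positive on the left. Thus $\ell$ is an affine function whose gradient $u$ is a unit vector. The \emph{cell} of $w$ is
$$\CC(w)=\{\ell:\ \sigma(v)\ell(v)>0\text{ for all }v\in V(w)\}.$$
A line of $\CC(w)$ crosses every $\Delta_j$ from $e_{j-1}$ to $e_j$, so it defines a geodesic with word $w$. Consequently, \emph{distinct words of length $n$ which have the same edge $e_i$, developed in the same position, have disjoint cells}. As cells are open, every word can be extended, and $p$ is non-decreasing.

\begin{lemma}\label{lem-cross}
There are constants $c_0\in(0,1)$ and $k_0$ with the following properties.
\begin{enumerate}
\item[(a)] A geodesic segment of length $T$ avoiding the vertices crosses at most $C(T+1)$ edges.
\item[(b)] Distinct points of $V(w)$ are at distance more than $c_0$.
\item[(c)] If $w$ has length $n$ and $k_0\le k\le n$, two points of $V(w)$ at distance at most $c_0k$ belong to $V(w')$ for some subword $w'$ of length $k$.
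\end{enumerate}
\end{lemma}
\begin{proof}
Call the common vertex of $e_{j-1}$ and $e_j$ the pivot of $\Delta_j$. A line turns by less than $\pi$ around a point, so only a bounded number of consecutive triangles have the same pivot. When the pivots of $\Delta_j$ and $\Delta_{j+1}$ differ, $e_{j-1}$ and $e_{j+1}$ are disjoint. There are finitely many such configurations, so their distance is at least $c$. This proves (a).

Let $v$ and $v'$ be endpoints of $e_i$ and $e_j$. A line of $\CC(w)$ crosses these edges at points at most $|v-v'|+C$ apart. By (a), $|i-j|\le C(|v-v'|+1)$, which gives (c). If $|v-v'|\le1$, both points belong to a subword of bounded length. There are finitely many of those, which gives (b).
\end{proof}

\subsection{Distance and measure on the space of lines}

From now on $n$ is larger than a suitable constant. Given a base point $o$, we set $\|f\|=|f(o)|+n|\nabla f|$ for affine functions, and $\dist(\ell,\ell')=\|\ell-\ell'\|$ for lines. We write $B(\ell,R)$ for closed balls. Note that
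\begin{equation}\label{eq-eval}
|\ell(z)-\ell'(z)|\le\max(1,|z-o|/n)\,\dist(\ell,\ell').
\end{equation}
For a word $w$ of length $n$, the base point will always be the midpoint of one of its edges, and $\rho(w)>0$ denotes the diameter of $\CC(w)$. By \eqref{eq-eval}, passing to another edge changes distances, hence $\rho(w)$, by a bounded factor. All the constants below are uniform in this choice.

Let $\theta$ be the angle of $u$ and let $s=\ell(o)$. The measure $\Leb=n\,d\theta\,ds$ does not depend on $o$, and $\Leb(B(\ell,R))\le CR^2$ for every $R$.

\begin{lemma}\label{lem-convex}
Let $w$ have length $n$. Its cell is connected, $\rho(w)\le C$, and two lines of the cell make an angle at most $C/n$. If $\ell_1,\dots,\ell_q$ lie in $\overline{\CC(w)}\cap B(\ell_1,\delta)$ and $f$ is a convex combination of them, then $f/|\nabla f|\in B(\ell_1,2\delta)$.
\end{lemma}
\begin{proof}
The cell is the image of a convex cone under $f\mapsto f/|\nabla f|$, so it is connected. By Lemma~\ref{lem-cross}(a), each of its lines travels a distance at least $cn$ from $e_0$ to $e_n$. Edges have bounded length, so two such lines make an angle at most $C/n$. Since also $|\ell(o)|\le C$, we get $\rho(w)\le C$.

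For the last assertion we may assume $\delta\le C$. We have $\|f-\ell_1\|\le\delta$ and $\|f\|\le n+C$. Moreover
$$1\ge|\nabla f|\ge\langle\nabla f,\nabla\ell_1\rangle\ge1-\frac{\delta^2}{2n^2}.$$
Normalization thus moves $f$ by at most $\delta^2(n+C)/n^2\le\delta$.
\end{proof}

\begin{lemma}\label{lem-two}
Let $v\ne v'$ be points at distance $O(n)$ from the base point. If two lines $\ell,\ell'$ make an angle at most $\pi/2$, and both pass within $\delta$ of $v$ and of $v'$, then
$$\dist(\ell,\ell')\le C_1\frac{n\delta}{|v-v'|}$$
for a constant $C_1\ge1$.
\end{lemma}
\begin{proof}
Put $\tau=\delta/|v-v'|$. The components of the gradients $u,u'$ in the direction of $v'-v$ are at most $2\tau$ in absolute value. If $\tau\le1/4$, both gradients are within $C\tau$ of a unit normal to $v'-v$, and it is the same normal because $\langle u,u'\rangle\ge0$. Hence $|u-u'|\le C\tau$, an inequality which is trivial for $\tau>1/4$. Finally $|\ell(o)-\ell'(o)|\le2\delta+Cn|u-u'|$, and $\delta\le Cn\tau$.
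\end{proof}

\section{Inner and outer approximations of a cell, and their comparison}\label{sec-approx}

A cell lies in the ball of radius $\rho(w)$ around any of its lines. The first subsection shows that it fills a definite part of this ball, and of the smaller ones, unless the line returns fast near the vertices. The second one studies the possible values of $\rho(w)$.

\subsection{Comparison in the case of slow returns}

We say that a line has a \emph{$(\rho,L)$-return} in $w$ if it passes within $\rho$ of two distinct points of $V(w)$ which are at most $L$ apart. By Lemma~\ref{lem-cross}(b), no line has a $(\rho,c_0)$-return.

\begin{proposition}\label{pro-inner}
Let $w$ have length $n$, and let $0<\rho\le\rho(w)$ and $0<L\le n$. If $\ell\in\CC(w)$ has no $(\rho,L)$-return in $w$, then
$$\Leb\big(\CC(w)\cap B(\ell,\rho)\big)\ge c\Big(\frac{\rho L}{n}\Big)^2.$$
\end{proposition}
\begin{proof}
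By connectedness there is $\ell'\in\CC(w)$ with $\dist(\ell,\ell')=\rho/4$. Let $\ell''=(\ell+\ell')/|u+u'|$. This line belongs to the cell, and to $B(\ell,\rho/2)$ by Lemma~\ref{lem-convex}.

Put $\eps=L/(8C_1n)$, and call $v\in V(w)$ \emph{tight} if $|\ell''(v)|\le\eps\rho$. The numbers $\ell(v)$ and $\ell'(v)$ have the same sign. At a tight point we thus have
$$|\ell(v)|+|\ell'(v)|\le2\eps\rho\le\rho.$$
If $v\ne v'$ were both tight, Lemma~\ref{lem-two} would give $\rho/4\le2C_1n\eps\rho/|v-v'|$, that is $|v-v'|\le L$. This would be a $(\rho,L)$-return of $\ell$. Hence there is $v_0\in V(w)$ such that no other point is tight.

For a small constant $c_1$, consider the lines $\tilde\ell$ which make an angle at most $c_1\eps\rho/n$ with $\ell''$ and satisfy
$$0\le\sigma(v_0)\big(\tilde\ell(v_0)-\ell''(v_0)\big)\le c_1\eps\rho.$$
They form a set of measure $2(c_1\eps\rho)^2$. They lie in $B(\ell'',\rho/2)$, and $|\tilde\ell-\ell''|<\eps\rho$ on $V(w)$. Therefore $\tilde\ell$ has the sign of $\ell''$ at every point which is not tight, and also at $v_0$ by construction. So $\tilde\ell\in\CC(w)\cap B(\ell,\rho)$.
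\end{proof}

\begin{lemma}\label{lem-pack}
Fix an index $i$ and a co-oriented edge $e$ placed in the plane, with its midpoint as base point. Fix a line $P$ and numbers $0<\rho\le R$, $0<L\le n$. Consider the words $w$ of length $n$ such that $e_i=e$, $\rho(w)\ge\rho$, and $\CC(w)$ meets $B(P,R)$.
\begin{enumerate}
\item[(a)] At most $C(Rn/\rho L)^2$ of them have in $\CC(w)\cap B(P,R)$ a line without $(\rho,L)$-return.
\item[(b)] Their total number is at most $C(Rn/\rho)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cells are disjoint. By Proposition~\ref{pro-inner}, each of those in (a) covers a measure at least $c(\rho L/n)^2$ of $B(P,2R)$. For (b), take $L=c_0$.
\end{proof}

\subsection{Orders of magnitude of the cells}

We have no lower bound on $\rho(w)$, since we make no Diophantine assumption. The next statement is a substitute for one.

\begin{proposition}\label{pro-scales}
There is a set $\Lambda_n$ of at most $n^C$ positive numbers such that, for every word $w$ of length $n$ and every choice of its base point, $\rho(w)\in[\lambda,2\lambda)$ for some $\lambda\in\Lambda_n$.
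\end{proposition}

It rests on the following variant of Goemans' lemma.

\begin{lemma}\label{lem-goemans}
Let $\xi\in\R^N$ and $H\ge1$. The non-zero numbers $|\langle\xi,a\rangle|$, where $a\in\Z^N$ and $\sum_i|a_i|\le H$, lie in at most $N$ intervals of the form $[t,NH^Nt]$ with $t>0$.
\end{lemma}
\begin{proof}
List the non-zero vectors $a$ by increasing value of $|\langle\xi,a\rangle|$. Keep those which are not in the span of their predecessors, and call them $a^1,\dots,a^q$, with $q\le N$. Given $a$, let $a^j$ be the last vector kept which does not come after $a$. Then $a=\sum_{i\le j}\gamma_ia^i$. By Cramer's rule each $\gamma_i$ is a quotient of two integer determinants, so $|\gamma_i|\le H^N$ by Hadamard's inequality. Hence
$$|\langle\xi,a^j\rangle|\le|\langle\xi,a\rangle|\le NH^N|\langle\xi,a^j\rangle|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-scales}]
We first compare $\rho(w)$ with an area. The affine functions $f$ such that $\sigma(v)f(v)\ge0$ on $V(w)$ form a polyhedral cone in a space of dimension three. It has non-empty interior, and it is pointed because $V(w)$ is not collinear. Its extreme rays are therefore spanned by lines $\ell_1,\dots,\ell_q\in\overline{\CC(w)}$, each passing through two distinct points of $V(w)$.

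Let $\delta=\max_i\dist(\ell_1,\ell_i)$. Lemma~\ref{lem-convex} gives $\delta\le\rho(w)\le4\delta$. Let the maximum be attained by a line through $v$ and $v'$, labelled so that $|\ell_1(v)|\ge|\ell_1(v')|$. By \eqref{eq-eval}, Lemma~\ref{lem-two} and Lemma~\ref{lem-cross}(b),
$$c|\ell_1(v)|\le\delta\le Cn|\ell_1(v)|.$$
If $\ell_1$ passes through $v_1\ne v_2$, then $A=|\det(v_2-v_1,v-v_1)|$ equals $|v_2-v_1|\,|\ell_1(v)|$. Thus $A\ne0$ and
\begin{equation}\label{eq-area}
cA/n\le\rho(w)\le CnA.
\end{equation}

Now choose for each triangle of the surface a positively oriented reference copy in $\mathbb C$. Let $z_1,\dots,z_r$ be the rotation parts of the gluing maps, and develop $w$ with $\Delta_1$ in its reference position. Every side of the strip is then a vector $z_1^{m_1}\cdots z_r^{m_r}b$, where $0\le m_i\le n$ and $b$ lies in a fixed finite set. The difference of two points of $V(w)$ is a sum of at most $n+1$ sides. By bilinearity, $\pm A$ is a sum of at most $(n+1)^2$ terms taken from a list of $N\le Cn^{2r}$ real numbers, and this list does not depend on $w$. By Lemma~\ref{lem-goemans}, the possible values of $A$ meet at most $n^C$ dyadic intervals. By \eqref{eq-area}, so do those of $\rho(w)$.
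\end{proof}

\section{Counting words according to their returns near the vertices}\label{sec-count}

This section proves Proposition~\ref{pro-cone}. Its main step is the following.

\begin{proposition}\label{pro-double}
Inequality \eqref{eq-main} holds for all large $n$ and all $k_0\le k\le n$.
\end{proposition}

Write a word of length $2n$ as $W=(e_{-n},\dots,e_n)$, with halves $w^-=(e_{-n},\dots,e_0)$ and $w^+=(e_0,\dots,e_n)$. We use the distance associated with the length $n$, based at the midpoint of $e_0$. Choose a line
$$\ell_W\in\CC(W)=\CC(w^-)\cap\CC(w^+),$$
and set $\rho_W=\min(\rho(w^-),\rho(w^+))$. We call $W$ \emph{fast} if $\ell_W$ has a $(\rho_W,c_0k)$-return in $w^-$ or in $w^+$, and \emph{slow} otherwise. Proposition~\ref{pro-double} is the sum of the next two lemmas.

\subsection{Slow returns}

\begin{lemma}
There are at most $C(n/k)^2p(n)$ slow words.
\end{lemma}
\begin{proof}
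By symmetry we may count only those with $\rho_W=\rho(w^-)$. Fix $w^-$, its development, and a line $P\in\CC(w^-)$. This fixes $e_0$ and $\rho=\rho_W$. The line $\ell_W$ lies in $\CC(w^+)\cap B(P,\rho)$ and has no $(\rho,c_0k)$-return in $w^+$. Also $\rho(w^+)\ge\rho$. Lemma~\ref{lem-pack}(a), with $R=\rho$ and $L=c_0k$, leaves at most $C(n/k)^2$ choices for $w^+$.
\end{proof}

\subsection{Fast returns}

\begin{lemma}
There are at most $n^Cp(k)$ fast words.
\end{lemma}
\begin{proof}
By symmetry we may assume that the return takes place in $w^+$, near two points $v\ne v'$. By Lemma~\ref{lem-cross}(c) they are vertices of a subword $w'=(e_i,\dots,e_{i+k})$ of $w^+$. Let $P$ be the line through $v$ and $v'$, oriented so as to make an angle at most $\pi/2$ with $\ell_W$. Let $\lambda\in\Lambda_n$ satisfy $\lambda\le\rho_W<2\lambda$. We record
$$i,\quad w',\quad v,v'\in V(w'),\quad\text{the orientation of }P,\quad\lambda.$$
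By Proposition~\ref{pro-scales} there are at most $n^Cp(k)$ such records. Let us fix one of them.

Develop $W$ with $w'$ in a fixed position, and move the base point to the midpoint of $e_i$. Then $P$ is a fixed line, and $\rho(w^+)\ge c\lambda$. Lemmas~\ref{lem-two} and~\ref{lem-cross}(b) give $\dist(\ell_W,P)\le Cn\lambda$. By Lemma~\ref{lem-pack}(b), with $\rho=c\lambda$ and $R=Cn\lambda$, there are at most $Cn^4$ choices for $w^+$.

Once $w^+$ is chosen, the edge $e_0$ and its position are known. Move the base point back to $e_0$. We still have $\dist(\ell_W,P)\le Cn\lambda$, with $\ell_W\in\CC(w^-)$ and $\rho(w^-)\ge\lambda$. The same lemma leaves at most $Cn^4$ choices for $w^-$. Each record therefore comes from at most $Cn^8$ words.
\end{proof}

\subsection{Proof of Proposition~\ref{pro-cone}}

Apply \eqref{eq-main} with $n=2^j$ and $k=2^{j-s}$, where $s=\lceil\sqrt j\,\rceil$. There are constants $C_2$ and $j_0$ such that, for $j\ge j_0$, we have $j-s\ge1$ and
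$$p(2^{j+1})\le2^{C_2\sqrt j}\,p(2^j)+2^{C_2j}\,p(2^{j-s}).$$
Choose $M\ge C_2+1$ such that $p(2^j)\le2^{Mj^{3/2}}$ for $1\le j\le j_0$. Assume that this bound holds up to some $j\ge j_0$. Since
$$j^{3/2}\le(j+1)^{3/2}-\sqrt j\qquad\text{and}\qquad(j-s)^{3/2}\le j^{3/2}-j,$$
each of the two terms above is at most $\frac12\,2^{M(j+1)^{3/2}}$. The bound thus holds for all $j$. As $p$ is non-decreasing, $p(n)\le\exp(C(\log n)^{3/2})$ for all $n\ge2$.

A saddle connection which is not an edge is determined by the sequence of edges it crosses. Indeed it joins the vertex facing the first edge to the vertex facing the last one.

A closed geodesic gives, over one period, a word $(e_0,\dots,e_j)$ with $e_j=e_0$. The direct isometry taking the first developed edge to the last one slides the developed line along itself, so it is a translation. Two closed geodesics with the same word hence develop into parallel lines. The lines between them are in the cell and also close up, so the two geodesics lie in the same cylinder.

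By Lemma~\ref{lem-cross}(a), the numbers of saddle connections and of maximal cylinders of length at most $n$ are both bounded by $C+\sum_{j\le Cn}p(j)$. This completes the proof.\qed

\section{Returns near the boundary in the case of polyhedra}\label{sec-poly}

We turn to point~\ref{point2}. An approximation of a line predicts its itinerary except when the line is close to a singular one, and we show that these returns depend on fewer parameters. The resulting induction on the dimension is in the spirit of the work of Buzzi \cite{buzzi} and of Kruglikov and Rypdal \cite{kr} on piecewise affine maps. Pl\"ucker coordinates make it available for billiards.

\subsection{Linearization}

Triangulate $Q$ by $K$ simplices. A small perturbation does not change the first $n$ faces hit by a trajectory, so we only consider trajectories which never meet the $(d-2)$-skeleton. Such a trajectory unfolds into a line crossing a \emph{chain} of simplices $\Delta_0,\Delta_1,\dots$. Here $\Delta_t$ is the image of a simplex of $Q$ by an isometry $g_t$, with $g_0$ the identity. When the line leaves $\Delta_t$ through a facet corresponding to the boundary of $Q$, the simplex $\Delta_{t+1}$ is the mirror image of $\Delta_t$. Otherwise it is the adjacent simplex. If $q(n)$ counts the chains $\Delta_0,\dots,\Delta_n$ followed by lines, then $p_Q(n)\le q(Kn)$.

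Represent the line through $a$ with direction $v$ by $x=(1,a)\wedge(0,v)$ in the Euclidean space $E=\bigwedge^2\R^{d+1}$, which has dimension $D$. To a $(d-2)$-face with ordered vertices $a_1,\dots,a_{d-1}$ we attach the non-zero linear form
$$\phi(x)=x\wedge(1,a_1)\wedge\dots\wedge(1,a_{d-1})\in\textstyle\bigwedge^{d+1}\R^{d+1}=\R.$$
The forms attached to the faces of a simplex are its \emph{tests}.

Consider a facet with vertices $a_1,\dots,a_d$, and let $\phi_i$ be the test which omits $a_i$. If the line meets the hyperplane of the facet transversally, the numbers $(-1)^i\phi_i(x)$ are the barycentric coordinates of the meeting point, multiplied by a factor whose sign gives the direction of crossing. If the line is parallel to the hyperplane, their sum is zero. So the line exits through the interior of this facet exactly when these $d$ numbers all have a prescribed strict sign. Hence the signs, in $\{-,0,+\}$, of the tests of $\Delta_t$ determine $\Delta_{t+1}$.

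Isometries act linearly on $E$ and carry tests to tests, up to a known sign. For $t\le n$ the translation part of $g_t$ is $O(n)$, so $g_t^{\pm1}$ acts with norm at most $n^C$. Let $\delta(k)\in(0,1]$ be the minimum of
$$\frac{|\phi_1\wedge\dots\wedge\phi_j|}{|\phi_1|\cdots|\phi_j|}$$
over all linearly independent families of tests taken from a single chain $\Delta_0,\dots,\Delta_{k-1}$. There are finitely many such families. For independent tests taken from $k$ consecutive simplices, starting at a time $t\le n$, the ratio is at least $\delta(k)n^{-C_3}$ for a constant $C_3$.

\subsection{Prediction of the signs}

A \emph{predictor} is a map which assigns a sign to each pair made of a finite chain $\Delta_0,\dots,\Delta_t$ and a test $\phi$ of $\Delta_t$. Let $U\subset E^*$ be a subspace. The predictor is \emph{$(U,n)$-correct} for a line $x$ if it returns the sign of $\phi(x)$ whenever $t<n$, the chain is the one followed by $x$, and $\phi\in U$.

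Let $b_j(n)$ be the least number with the following property: for every $U$ of dimension at most $j$, some family of at most $e^{b_j(n)}$ predictors contains a $(U,n)$-correct one for each line. Clearly $b_1(n)\le\log3$. An $(E^*,n)$-correct predictor reconstructs the chain from $\Delta_0$, so
\begin{equation}\label{eq-q}
q(n)\le Ke^{b_D(n)}.
\end{equation}

\begin{proposition}\label{pro-predict}
For $2\le j\le D$ and $2\le k\le n$,
$$b_j(n)\le C\log\frac{n}{\delta(k)}+j\Big\lceil\frac nk\Big\rceil b_{j-1}(k).$$
\end{proposition}
\begin{proof}
We may assume $\dim U=j$. A single predictor serves all the lines $x$ which annihilate $U$. For the others, let $y\in U^*$ be the restriction of $x$ to $U$, divided by its norm. Put $\eta=\delta(k)n^{-C_3}/2j$. Choose $y'$ with $|y-y'|\le\eta$ in a fixed net of at most $(C/\eta)^j$ unit vectors. Call a test $\phi\in U$ \emph{doubtful} if $|y'(\phi)|\le\eta|\phi|$. For any other test in $U$, the sign of $\phi(x)$ is that of $y'(\phi)$, and this is what we predict.

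Cut time into $\lceil n/k\rceil$ blocks of length at most $k$. If $\phi_1,\dots,\phi_j$ are doubtful, expand their determinant in an orthonormal basis of $U^*$ containing $y'$. This gives
$$|\phi_1\wedge\dots\wedge\phi_j|\le j\eta\,|\phi_1|\cdots|\phi_j|.$$
By the choice of $\eta$, the doubtful tests of one block therefore span a space of dimension at most $j-1$.

Let $U_t$ be the span of the doubtful tests met in the current block up to time $t$ included. It can be computed from $y'$ and $\Delta_0,\dots,\Delta_t$, and it grows at most $j-1$ times in each block. Whenever it grows, we apply $g_t^{-1}$ and switch to a predictor which is correct for the image of $U_t$ during the next $k$ steps. This predictor handles all doubtful tests until the next growth or the end of the block. It belongs to a family attached to the image of $U_t$, so it is specified by an integer at most $e^{b_{j-1}(k)}$.

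We have built a $(U,n)$-correct predictor which is determined by $y'$ and by a list of $(j-1)\lceil n/k\rceil$ such integers. Counting these data gives the bound.
\end{proof}

\subsection{Proof of point~\ref{point2}}

For each fixed $k$, Proposition~\ref{pro-predict} gives
$$\limsup_{n\to\infty}\frac{b_j(n)}n\le j\,\frac{b_{j-1}(k)}k.$$
By induction on $j$ we get $b_j(n)=o(n)$. Then \eqref{eq-q} yields $\log p_Q(n)=o(n)$.

Suppose now that the vertices are algebraic. Cutting $Q$ along the hyperplanes of its faces and subdividing barycentrically, we obtain a triangulation with algebraic vertices. The reflections then have entries in a fixed number field. Consider a minor formed from the coordinates of tests of a chain of $k$ simplices. After multiplication by $N^k$, for a fixed integer $N$, it is an algebraic integer whose conjugates are all at most $e^{Ck}$ in modulus. If it is not zero, its norm over $\mathbb Q$ is at least $1$ in absolute value, so the minor is at least $e^{-Ck}$ in modulus. Since $|\phi|\le e^{Ck}$ for these tests, $\delta(k)\ge e^{-Ck}$.

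Assume $b_{j-1}(k)\le Ck^{1-1/(j-1)}$, which is true for $j=2$. Taking $k=\lceil n^{1-1/j}\rceil$ in Proposition~\ref{pro-predict} gives
$$b_j(n)\le Ck+Cnk^{-1/(j-1)}\le Cn^{1-1/j}.$$
The case $j=D$ and \eqref{eq-q} finish the proof.\qed

\end{document}
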